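\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qb}{\overline{\mathbb{Q}}_p}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\bs}{\backslash}

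\begin{document}
\title[]{Modular forms of small weight on congruence covers of a non-congruence curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a subgroup of finite index in $\SL_2(\Z)$, with a unitary multiplier system. For congruence groups, power-saving bounds on the number of weight one forms come from Hecke operators and Galois representations. For other groups these tools are missing, and the trace formula saves only a logarithm. We show that for every $\Gamma$ the weight one forms on the congruence cover of prime level $p$ span a space of dimension $O(p^{2+\epsilon})$, while the cover has degree about $p^3$. The exponent is optimal. At level $\Gamma_0(p)$ the dimension is bounded. We also show that in any fixed weight $k<1$ only boundedly many irreducible representations of $\SL_2(\F_p)$ occur.
\end{abstract}
\maketitle

\section*{Introduction}
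Let $\Delta=\SL_2(\Z)$, let $\Gamma\subset\Delta$ be a subgroup of finite index $\mu$, and let $v$ be a unitary multiplier system of real weight $k>0$ on $\Gamma$. For a subgroup $\Gamma'\subset\Gamma$ of finite index, we write $M_k(\Gamma',v)$ for the space of holomorphic modular forms of weight $k$ and multiplier $v$ on $\Gamma'$. We study these spaces for the groups
\[
\Gamma(q)=\Gamma\cap\Delta(q),\qquad \Gamma_1(q)=\Gamma\cap\Delta_1(q),\qquad \Gamma_0(q)=\Gamma\cap\Delta_0(q),
\]
where $\Delta(q)$, $\Delta_1(q)$ and $\Delta_0(q)$ are the standard congruence subgroups of $\Delta$. The group $\Gamma$ itself need not be a congruence group.

For $k\geq2$ the dimension is given by the Riemann--Roch theorem. For $k\le 1$ there is no such formula, and the basic problem is to bound the dimension by a power of the index with exponent less than one. Forms of weight $k<1$ generate non-tempered representations, to which the counting method of Sarnak and Xue \cite{SX} is suited. Forms of weight one generate a limit of discrete series. This representation is tempered, and here the trace formula saves only a logarithm; see the introduction of \cite{Duke}, where this bound is attributed to Sarnak.

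In the congruence case a power saving in weight one was first obtained by Duke \cite{Duke}, and was improved and extended in \cite{MV,BG}. These results rest on the Galois representations of Deligne and Serre \cite{DS}, which force relations among the Hecke eigenvalues. For a non-congruence group the Hecke operators factor through the congruence closure \cite{Berger}, and such arguments do not get started. To our knowledge, no power saving at prime level was known in this case. In this paper we prove one for every $\Gamma$ and every $v$, with the best possible exponent.

We call a prime $p\geq5$ \emph{good} for $\Gamma$ if $\Gamma\supset\Gamma^*\cap\Delta(M)$ for some normal subgroup $\Gamma^*\subset\Delta$ of finite index prime to $p$ and some $M$ prime to $p$. Taking for $\Gamma^*$ the normal core of $\Gamma$, whose index divides $\mu!$, we see that every prime $p>\max\{\mu,3\}$ is good. Let $\tau$ denote the divisor function.

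\begin{thm}\label{t:main}
Let $v$ be a multiplier system of weight one on $\Gamma$, and let $p$ be a good prime. Then
\begin{align*}
\dim M_1(\Gamma_0(p),v)&\leq 3(\mu+1),\\
\dim M_1(\Gamma_1(p),v)&\lesssim \mu\, p\,\tau(p-1),\\
\dim M_1(\Gamma(p),v)&\lesssim \mu\, p^2\,\tau(p^2-1),
\end{align*}
with absolute implied constants.
\end{thm}

The three groups have index about $p$, $p^2$ and $p^3$ in $\Gamma$, so each bound saves a factor $p^{1-\epsilon}$. Since the dependence on $\mu$ is linear, the theorem also applies at composite levels.

\begin{cor}\label{c:composite}
If $p$ is good for $\Gamma$ and divides $q$ exactly once, then
\[
\dim M_1(\Gamma(q),v)\lesssim_\epsilon [\Delta:\Gamma(q)]\,p^{-1+\epsilon}.
\]
\end{cor}

\begin{rem}
Apart from the divisor functions, the growth in $p$ in Theorem \ref{t:main} is optimal. If $\Gamma\subset\Delta(3)$ and $v=1$, then by Riemann--Roch each dimension is at least half the number of cusps. Above each cusp of $\Gamma$, the three groups have $2$, $2(p-1)$ and $p^2-1$ cusps respectively. The last exponent is optimal for cusp forms too. Take $\Gamma=\Delta$, the multiplier $v$ of $\eta^2$, and $p\equiv1\pmod{12}$. Then every element of $M_1(\Delta(p),v)$ is a cusp form, and Riemann--Roch shows that the dimension is at least $5(p^2-1)/24$.
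\end{rem}

Theorem \ref{t:main} comes from a bound for individual multiplicities, valid in every weight. For good $p$ we have $\Gamma/\Gamma(p)\cong G:=\SL_2(\F_p)$, and this group acts on $M_k(\Gamma(p),v)$. We denote by $m_k(\pi)$ the multiplicity of an irreducible representation $\pi$ in this space. Apart from the trivial and the Steinberg representations, each $\pi$ is attached to a nontrivial character of a maximal torus of $G$ (see \S\ref{s:reps}). We call the order of this character the \emph{order} of $\pi$, and we give the Steinberg representation the order $\infty$.

\begin{thm}\label{t:mult}
Let $p$ be a good prime, let $\pi$ be a nontrivial irreducible representation of $G$ of order $r$, and set
\[
A=(k-1)p+1+\frac{p+1}{r}.
\]
If $A<0$ then $m_k(\pi)=0$. Otherwise $m_k(\pi)\leq2(\mu A+1)$.
\end{thm}

Below weight one this is a vanishing theorem.

\begin{cor}\label{c:small}
Let $0<k<1$ and let $p$ be good for $\Gamma$.
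\begin{enumerate}
\item If $k<\frac{p-3}{2p}$, then $M_k(\Gamma(p),v)=M_k(\Gamma,v)$.
\item There is $p_0$, depending only on $k$, such that for $p\geq p_0$ every nontrivial representation occurring in $M_k(\Gamma(p),v)$ has order at most $1/(1-k)$. In particular, the number of irreducible representations that occur is bounded in terms of $k$.
\end{enumerate}
\end{cor}

\begin{rem}
A holomorphic form of weight $k$ gives an eigenfunction of the weight $k$ Laplacian with eigenvalue $\frac k2(1-\frac k2)$. The weights $\frac13$, $\frac12$ and $1$ thus correspond to the bound $\frac5{36}$ of Sarnak and Xue, to Selberg's bound $\frac3{16}$, and to his conjectured bound $\frac14$ \cite{Selberg}. For holomorphic forms with an arbitrary multiplier, part (1) is an analogue of Selberg's theorem. Part (2) is an analogue of his conjecture, for all but boundedly many of the $p+4$ irreducible representations of $G$. The threshold in (1) is attained by the forms of weight $\frac{p-3}{2p}$ that define Klein's $z$-curve \cite{AR,Ibukiyama}. For $k<\frac23$ and large $p$, part (2) leaves only the trivial representation and the four of dimension $\frac{p\pm1}2$, as it happens for the theta series of Serre and Stark \cite{SS}.
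\end{rem}

Our proof is modelled on the argument of Sarnak and Xue \cite{SX}. They compare an upper bound for multiplicities, obtained by counting lattice points, with the fact that nontrivial representations of $G$ have large dimension. Both ingredients are too weak in weight one, and we replace them by statements in characteristic $p$.

Let $V_j=\Sym^j(\overline\F_p^{\,2})$, $0\leq j\leq p-1$, be the irreducible representations of $G$ over $\overline\F_p$. A field isomorphism $\iota\colon\C\to\Qb$ allows us to reduce a complex representation $W$ of $G$ modulo $p$. We write $[W:V_j]_\iota$ for the multiplicity of $V_j$ as a composition factor of the reduction. The upper bound says that large composition factors are rare.

\begin{thm}\label{t:upper}
Let $p$ be a good prime. For every $\iota$ and every $0\le j\le p-1$,
\[
[M_k(\Gamma(p),v):V_j]_\iota\leq
\begin{cases}
2\bigl(\mu(kp-j)+1\bigr)& j\leq kp,\\
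0& j>kp.
\end{cases}
\]
\end{thm}

For a fixed $\iota$, the largest composition factor of a typical $\pi$ has dimension well below $p$, and Theorem \ref{t:upper} saves only a constant in weight one. However, the bound holds for all $\iota$, so we may choose $\iota$ to suit $\pi$.

\begin{thm}\label{t:lower}
Let $\pi$ be a nontrivial irreducible representation of $G$ of order $r$. Then there are $\iota$ and $j\geq p-1-\frac{p+1}{r}$ such that $[\pi:V_j]_\iota\geq1$.
\end{thm}

Theorem \ref{t:mult} follows on comparing these two statements.

\begin{rem}
The geometry behind Theorem \ref{t:upper} is the description of modular curves in characteristic $p$ by Katz and Mazur \cite{KM}. Bounding sections by specializing a modular curve at a prime dividing the level is an idea of Ogg \cite{Ogg}. The passage from level $p$ to forms modulo $p$ of varying weight goes back to Serre, and is developed in \cite{AS,Gross}. Restriction to the supersingular points is used in \cite{Serre}. Theorem \ref{t:lower} is read off from the classical decomposition matrix of $G$. What we add is the estimate of Theorem \ref{t:upper}, which needs no Hecke operators and no rationality of $v$, and the choice of $\iota$ in terms of $\pi$.
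\end{rem}

\begin{rem}
The method has clear limits. It says nothing about Maass forms. In weight one it saves only a constant for an individual $\pi$ of bounded order, and the saving in Theorem \ref{t:main} arises because there are few such $\pi$. Finally, it uses one prime at a time, so Corollary \ref{c:composite} gives no power saving when all prime factors of $q$ are small.
\end{rem}

\section{Background and notation}
The notation $A\lesssim B$ means $A\le cB$ with a constant $c$ that depends only on the parameters shown as subscripts. Throughout, $p\geq5$ is a good prime for $\Gamma$.

\subsection{Representations of $\SL_2(\F_p)$}\label{s:reps}
The facts in this subsection can be found in \cite{Bonnafe}. Let $B=TU\subset G$ be the upper triangular subgroup, where $T\cong\F_p^\times$ is the diagonal torus and $U$ is unipotent. Let $T'\cong\{t\in\F_{p^2}:t^{p+1}=1\}$ be a non-split torus. Every element of order prime to $p$ is conjugate into $T$ or $T'$.

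A character $\chi$ of $T$ gives the principal series $I(\chi)=\Ind_B^G\chi$, and a nontrivial character $\theta$ of $T'$ gives a cuspidal representation $D(\theta)$. On elements of order prime to $p$ their characters are as follows.
\begin{equation}\label{e:table}
\begin{array}{c|ccc}
 & t=\pm1 & t\in T\smallsetminus\{\pm1\} & t\in T'\smallsetminus\{\pm1\}\\ \hline
I(\chi) & (p+1)\chi(t) & \chi(t)+\chi(t)^{-1} & 0\\
D(\theta) & (p-1)\theta(t) & 0 & -\theta(t)-\theta(t)^{-1}
\end{array}
\end{equation}
These representations are irreducible when the character has order $r\geq3$. When $r=2$, each is a sum of two irreducible representations of equal dimension. Finally, $I(1)=1\oplus\St$. Every irreducible representation arises in this way, and determines the torus and the character up to inversion. In particular, there are at most $2\varphi(r)$ irreducible representations of finite order $r$ attached to each torus.

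We have $\dim\pi^U\leq2$ for all irreducible $\pi$, and $\pi^U=0$ for those attached to $T'$. The only irreducible representations with a $B$-fixed vector are $1$ and $\St$, and in both cases the fixed space is a line.

In characteristic $p$, the representations $V_0,\ldots,V_{p-1}$ are irreducible and exhaust the irreducible representations of $G$. For $0\leq a\leq p-2$, the representation induced from the character $t\mapsto t^a$ of $B$ has the two composition factors $V_a$ and $V_{p-1-a}$. Hence, summing over all characters $\xi\colon B\to\overline\F_p^\times$,
\begin{equation}\label{e:two}
\sum_\xi[\Ind_B^G\xi:V_j]\leq2\qquad(0\le j\le p-1).
\end{equation}

\subsection{Multiplier systems}
For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma$ and $z$ in the upper half plane $\calH$, put $J(\gamma,z)=v(\gamma)(cz+d)^k$. That $v$ is a unitary multiplier system means that $|v|=1$, that $J$ is a cocycle, and that $J(-I,z)=1$ if $-I\in\Gamma$. Then $(f|\gamma)(z)=J(\gamma,z)^{-1}f(\gamma z)$ is a right action, and $\gamma\cdot f=f|\gamma^{-1}$ is an action of $\Gamma/\Gamma(p)$ on $M_k(\Gamma(p),v)$.

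Let $\Gamma^*$ and $M$ be as in the definition of a good prime, and put $N=3M[\Delta:\Gamma^*]$. The group $\Gamma(3)$ contains all $\Delta$-conjugates of $\left(\begin{smallmatrix}1&N\\0&1\end{smallmatrix}\right)$. Since $p\nmid N$, it maps onto $G$, and its cusp widths are prime to $p$. It follows that $M_k(\Gamma(p),v)$ is a $G$-submodule of $M_k(\Gamma(3p),v)$. Moreover, $p$ is good for $\Gamma(3)$, and
\[
n:=[\Delta(3):\Gamma(3)]\leq\mu.
\]
In proving Theorem \ref{t:upper} we may therefore replace $\Gamma$ by $\Gamma(3)$, provided that we prove the bound with $n$ in place of $\mu$.

\subsection{Modular forms as sections}\label{s:sections}
Assume now that $\Gamma\subset\Delta(3)$. Then $\Gamma$ acts freely on $\calH$ and all its cusps are regular. Let $X$ and $Y$ be the compactifications of $\Gamma\bs\calH$ and $\Gamma(p)\bs\calH$. The map $\phi\colon Y\to X$ is a Galois cover with group $G$. It is unramified away from the cusps, and has ramification index $p$ above every cusp $c$ of $X$. Write $\phi^*c=pC_c$.

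Let $q_c$ be the usual local parameter at $c$. A form on $\Gamma$ has an expansion at $c$ in powers $q_c^{\alpha_c+i}$, $i\geq0$, where $\alpha_c\in[0,1)$ depends only on $v$. The cocycle $J$ defines a line bundle on $\Gamma\bs\calH$, which we extend to a line bundle $L$ on $X$ by taking $q_c^{\alpha_c}$ as a generator at $c$. Thus $M_k(\Gamma,v)=H^0(X,L)$. The image of $\Gamma$ in $\mathrm{PSL}_2(\Z)$ has index $12n$, so the valence formula \cite[Ch.~4]{Rankin} reads
\begin{equation}\label{e:valence}
\deg L+\sum_c\alpha_c=kn.
\end{equation}

At a cusp of $Y$ above $c$ we have the local parameter $w=q_c^{1/p}$. A function $q_c^{\alpha_c}g(w)$ is bounded exactly when $g$ has a pole of order at most $\lfloor p\alpha_c\rfloor$. Therefore, as representations of $G$,
\begin{equation}\label{e:sections}
M_k(\Gamma(p),v)=H^0(Y,L_Y),\qquad L_Y=\phi^*L\otimes\calO_Y\Bigl(\sum_c\lfloor p\alpha_c\rfloor C_c\Bigr).
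\end{equation}
As $\deg C_c=|G|/p$, we get from \eqref{e:valence} that
\begin{equation}\label{e:degree}
\deg L_Y\leq|G|\,kn=p(p^2-1)kn.
\end{equation}
From here on we use nothing about $L$ except its degree. This is why $v$ and $\iota$ can be arbitrary.

\section{Proof of Theorem \ref{t:upper}}
We keep the assumption $\Gamma\subset\Delta(3)$ and fix $\iota$. The curves $X$ and $Y$, their cusps, the action of $G$ and the bundle $L$ are all algebraic, and we transport them to $\Qb$ by $\iota$. Let $K$ be a finite extension of the maximal unramified extension of $\Q_p$ over which they are defined. We enlarge $K$ when necessary, and assume that it contains the roots of unity of order $|G|$. Let $R$ be its ring of integers, $\widehat R$ the completion of $R$, $\varpi$ a uniformizer, and $\kappa=\overline\F_p$ the residue field.

\subsection{The integral model}
Let $\calZ$ and $\calW$ be the compactified moduli schemes over $R$ of elliptic curves with full Drinfeld level structure of level $3$ and $3p$ respectively. In each case the Weil pairing is fixed to be the image under $\iota$ of the standard root of unity. Their generic fibres are the curves of $\Delta(3)$ and $\Delta(3p)$. The scheme $\calZ$ is smooth and proper over $R$, the map $\calW\to\calZ$ is finite and flat, and $G$ acts on $\calW$ over $\calZ$. We use the following results of \cite{KM}.

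\begin{enumerate}
\item[(KM1)] The completions of $\calZ$ and $\calW$ at their cusps are $\widehat R[[q^{1/3}]]$ and $\widehat R[[q^{1/3p}]]$, where $q$ is the Tate parameter \cite[Theorem 10.9.1]{KM}.
\item[(KM2)] The curve $\calZ_\kappa$ has exactly $p-1$ supersingular points \cite[\S12.4]{KM}.
\item[(KM3)] The curve $\calW_\kappa$ is reduced. It is the union of $p+1$ smooth curves, which $G$ permutes as it permutes $\mathbb{P}^1(\F_p)$. There is exactly one point above each supersingular point of $\calZ_\kappa$, and all $p+1$ curves pass through it \cite[Theorem 13.7.6]{KM}.
\item[(KM4)] At such a point, the maximal ideal of the complete local ring of $\calW_\kappa$ is generated by $x(P)$ and $x(Q)$. Here $(P,Q)$ is the universal Drinfeld basis of the $p$-torsion, and $x$ is a parameter on the formal group \cite[\S\S5.3--5.4]{KM}.
\end{enumerate}

We first carry this description over to $Y$.

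\begin{prop}\label{p:model}
The cover $\phi$ extends to a finite morphism $\phi\colon\calY\to\calX$ of flat proper $R$-schemes, with $G$ acting on $\calY$ over $\calX$, such that the following hold.
\begin{enumerate}
\item $\calX$ is smooth over $R$, and each $C_c$ extends to a $G$-stable Cartier divisor on $\calY$.
\item $\calY_\kappa$ is reduced and has $p+1$ irreducible components. These are smooth, and $G$ permutes them as it permutes $\mathbb{P}^1(\F_p)$.
\item There is a set $S$ of $(p-1)n$ points of $\calY_\kappa$, each fixed by $G$ and lying on every component. The cotangent space of $\calY_\kappa$ at each point of $S$ is a quotient of $V_1$.
\end{enumerate}
\end{prop}

\begin{proof}
A superscript $\circ$ will denote the complement of the cusps. The group $\Gamma^*\cap\Delta(3)$ defines a Galois cover of the generic fibre of $\calZ^\circ$, of degree prime to $p$. By Grothendieck's specialization theorem \cite[Exp.~XIII, \S2]{SGA1}, after enlarging $K$ this cover extends to a finite \'etale cover of $\calZ^\circ$. The cover defined by $\Delta(3M)$ extends as well, by its moduli interpretation, since $p\nmid M$. As $\Gamma$ contains the intersection of these two groups, $X^\circ$ is a quotient of a component of their fibre product. Hence it extends to a finite \'etale cover $\calX^\circ\to\calZ^\circ$ of degree $n$.

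Let $\calX$ be the normalization of $\calZ$ in this cover. The ramification indices at the cusps are prime to $p$. By Abhyankar's lemma \cite[Exp.~XIII, \S5]{SGA1}, $\calX$ is smooth over $R$, and its completion at a cusp is $\widehat R[[u]]$ with $u^e=q^{1/3}$ and $p\nmid e$. Its special fibre is connected by Zariski's connectedness theorem, and hence irreducible.

Let $\calY$ be the normalization of $\calX\times_\calZ\calW$. Its generic fibre is $Y$, because $\Gamma$ maps onto $G$. Away from the cusps, the fibre product is \'etale over $\calW^\circ$. There it is flat over $R$, with smooth generic fibre and reduced special fibre, so it is already normal. At a cusp, (KM1) shows that its completion is $\widehat R[[u,s]]/(u^e-s^p)$. Since $e$ is prime to $p$, the normalization of this ring is $\widehat R[[w]]$, with $u=w^p$ and $s=w^e$. So $\calY$ is smooth along the cusps, which proves (1).

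It follows that $\calY_\kappa$ is reduced, and that the preimages in $\calY_\kappa$ of the $p+1$ curves of (KM3) are smooth. By (KM2), $\calX_\kappa$ has $(p-1)n$ supersingular points. By (KM3), exactly one point of $\calY_\kappa$ lies above each of them, and this point belongs to all $p+1$ preimages. Let $S$ be the set of these points. They are fixed by $G$. Every irreducible component of $\calY_\kappa$ maps onto $\calX_\kappa$, and so contains $S$. As the preimages are smooth, each of them is irreducible. This proves (2).

Finally, $\calY\to\calW$ is \'etale at the points of $S$, so by (KM4) the cotangent space there is spanned by $x(P)$ and $x(Q)$. The formal group law gives
\[
x(aP+bQ)\equiv a\,x(P)+b\,x(Q)
\]
modulo the square of the maximal ideal. The cotangent space is thus a quotient of the standard representation. Conventions for the action of $G$ do not matter here, since $V_1$ is its only irreducible representation of dimension two. This proves (3).
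\end{proof}

\subsection{Sections on the special fibre}
We need an elementary estimate for eigenspaces.

\begin{lem}\label{l:eigen}
Let $E$ be a smooth connected projective curve over $\kappa$ on which $T$ acts faithfully, and let $\calN$ be a $T$-linearized line bundle of degree $D\ge0$. Then every $T$-eigenspace in $H^0(E,\calN)$ has dimension at most $\frac{D}{p-1}+1$.
\end{lem}

\begin{proof}
The quotient map $\psi\colon E\to E/T$ has degree $p-1$. Let $f_0$ be a nonzero vector in the eigenspace, and let $F$ be the largest effective divisor on $E/T$ with $\psi^*F\leq\operatorname{div}(f_0)$. If $f$ lies in the same eigenspace, then $f/f_0$ is a function on $E/T$ whose polar divisor is at most $F$. The dimension is therefore at most $\deg F+1$, and $(p-1)\deg F\leq D$.
\end{proof}

Since $\calX$ is regular, $L$ extends to a line bundle on $\calX$. By Proposition \ref{p:model}(1), the formula \eqref{e:sections} then defines a $G$-linearized line bundle $\calL$ on $\calY$ extending $L_Y$.

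\begin{prop}\label{p:special}
Let $0\leq j\leq p-1$. The multiplicity of $V_j$ as a composition factor of $H^0(\calY_\kappa,\calL)$ is zero if $j>kp$, and is at most $2(n(kp-j)+1)$ otherwise.
\end{prop}

\begin{proof}
Let $\frakm$ be the ideal sheaf of $S$ in $\calY_\kappa$, and write $\calL$ also for the restriction of $\calL$ to $\calY_\kappa$. We have an exact sequence of $G$-modules
\[
0\to H^0(\calY_\kappa,\frakm^j\calL)\to H^0(\calY_\kappa,\calL)\to H^0(\calY_\kappa,\calL/\frakm^j\calL).
\]
The last term is filtered by the spaces $(\frakm_y^i/\frakm_y^{i+1})\otimes\calL_y$, with $y\in S$ and $0\leq i<j$. The group $G$ is perfect, so it acts trivially on the line $\calL_y$. By Proposition \ref{p:model}(3), each of these spaces is a quotient of $\Sym^iV_1=V_i$. Hence $V_j$ does not occur in the last term.

Let $E$ be the component of $\calY_\kappa$ with stabilizer $B$, and put $\calN=\calL|_E(-jS)$. As $\calY_\kappa$ is reduced, a section is determined by its restrictions to the components. This gives an injection of $G$-modules
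\[
H^0(\calY_\kappa,\frakm^j\calL)\hookrightarrow\Ind_B^GH^0(E,\calN).
\]
The degree of $\calL$ on $\calY_\kappa$ equals $\deg L_Y$ by flatness, and it is shared equally by the $p+1$ components. From \eqref{e:degree} and $|S|=(p-1)n$ we obtain
\[
\deg\calN\leq p(p-1)kn-j(p-1)n=(p-1)\,n(kp-j).
\]
If $\deg\calN<0$, then $H^0(E,\calN)=0$ and we are done. This is the case whenever $j>kp$.

Suppose that $\deg\calN\geq0$. The cotangent line of $E$ at a point of $S$ is a $T$-quotient of $V_1$. So $T$ acts on it by $t\mapsto t^{\pm1}$, and in particular acts faithfully on $E$. The composition factors of $H^0(E,\calN)$ as a $B$-module are characters. Since $|T|$ is prime to $p$, the multiplicity of each is the dimension of a $T$-eigenspace. By Lemma \ref{l:eigen} this is at most $n(kp-j)+1$. Induction is exact, so \eqref{e:two} gives the stated bound.
\end{proof}

To finish the proof of Theorem \ref{t:upper}, let $\Lambda=H^0(\calY,\calL)$. Since $\calY$ is proper and flat over $R$, this is a $G$-stable lattice in $H^0(Y_K,L_Y)$. The exact sequence
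\[
0\to\calL\xrightarrow{\ \varpi\ }\calL\to\calL|_{\calY_\kappa}\to0
\]
embeds $\Lambda/\varpi\Lambda$ in $H^0(\calY_\kappa,\calL)$. By \eqref{e:sections}, the multiplicity of $V_j$ in $\Lambda/\varpi\Lambda$ is $[M_k(\Gamma(p),v):V_j]_\iota$. The theorem now follows from Proposition \ref{p:special} and $n\leq\mu$. \qed

\section{Proof of Theorem \ref{t:lower}}
For $t\in\overline\F_p^\times$ let $\tilde t\in\Qb$ be its Teichm\"uller lift. At a non-central element with eigenvalues $t^{\pm1}$, the Brauer character of $V_j$ takes the value
\[
\frac{\tilde t^{\,j+1}-\tilde t^{\,-j-1}}{\tilde t-\tilde t^{\,-1}},
\]
and at $\pm1$ it takes the value $(\pm1)^j(j+1)$. We have $\tilde t^{\,p}=\tilde t$ on $T$ and $\tilde t^{\,p}=\tilde t^{\,-1}$ on $T'$. Comparing with \eqref{e:table}, we find the composition factors of the reductions:
\begin{equation}\label{e:decomp}
\begin{aligned}
I(\tilde t^{\,a})&:\quad V_{p-1-a}\ \text{ and }\ V_a &&(0\leq a\leq\tfrac{p-1}2),\\
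D(\tilde t^{\,a})&:\quad V_{p-1-a}\ \text{ and }\ V_{a-2} &&(1\leq a\leq\tfrac{p+1}2),
\end{aligned}
\end{equation}
where $V_{-1}=0$.

Taking $a=0$ shows that $\St$ reduces to $V_{p-1}$ for every $\iota$. This settles the case $r=\infty$.

Now let $\pi$ be attached to a character $\chi$ of order $r\geq2$ of one of the two tori. That torus is cyclic of order $h=p\mp1$. Put $a=h/r$. The automorphisms of $\C$ permute the primitive $r$-th roots of unity transitively, so we can choose $\iota$ such that $\iota\circ\chi$ is the character $t\mapsto\tilde t^{\,a}$.

If $r\geq3$, then $\pi$ is the whole of the corresponding representation in \eqref{e:decomp}, and its reduction contains $V_{p-1-a}$. If $r=2$, the two factors in \eqref{e:decomp} are both $V_{p-1-a}$, so each of the two irreducible summands reduces to $V_{p-1-a}$. In either case $[\pi:V_{p-1-a}]_\iota\geq1$, and $a\leq(p+1)/r$. \qed

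\section{Proof of Theorems \ref{t:main} and \ref{t:mult}}

\subsection{Individual multiplicities}
Let $\pi$ be nontrivial of order $r$, and choose $\iota$ and $j$ as in Theorem \ref{t:lower}. The composition factors of a reduction do not depend on the choice of lattice, and are additive in direct sums. Hence
\[
m_k(\pi)\leq[M_k(\Gamma(p),v):V_j]_\iota .
\]
Moreover,
\[
kp-j\leq(k-1)p+1+\frac{p+1}r=A,
\]
so Theorem \ref{t:mult} follows from Theorem \ref{t:upper}.

We deduce Corollary \ref{c:small}. Every nontrivial $\pi$ has $r\geq2$, so $A\leq kp-\frac{p-3}2$. Under the hypothesis of (1) this is negative, and $G$ acts trivially on $M_k(\Gamma(p),v)$. For (2), let $r_0$ be the least integer greater than $1/(1-k)$. If $r\geq r_0$, then
\[
A\leq\Bigl(k-1+\frac1{r_0}\Bigr)p+2,
\]
which is negative once $p$ is large in terms of $k$. The last assertion follows from the count of representations of given order in \S\ref{s:reps}.

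\subsection{Weight one}
Let $k=1$. By \S\ref{s:sections} applied to $\Gamma(3)$, we have $m_1(1)=\dim M_1(\Gamma,v)\leq\mu+1$, since the line bundle there has degree at most $n\le\mu$. Theorem \ref{t:mult} gives $m_1(\St)\leq2(\mu+1)$. For $\pi$ of finite order $r$, which satisfies $r\leq p+1$, it gives
\begin{equation}\label{e:one}
m_1(\pi)\lesssim\frac{\mu p}{r}.
\end{equation}

The spaces $M_1(\Gamma_0(p),v)$ and $M_1(\Gamma_1(p),v)$ consist of the vectors in $M_1(\Gamma(p),v)$ fixed by $B$ and by $U$ respectively. By \S\ref{s:reps},
\[
\dim M_1(\Gamma_0(p),v)=m_1(1)+m_1(\St)\leq3(\mu+1).
\]
Only representations attached to $T$ contribute to the $U$-fixed vectors besides $1$ and $\St$, so \eqref{e:one} yields
\[
\dim M_1(\Gamma_1(p),v)\lesssim\mu+\sum_{r\mid p-1}\varphi(r)\frac{\mu p}{r}\lesssim\mu\,p\,\tau(p-1).
\]
Finally, every irreducible representation has dimension at most $p+1$, so
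\[
\dim M_1(\Gamma(p),v)\lesssim\mu p+p\sum_{h=p\pm1}\ \sum_{r\mid h}\varphi(r)\frac{\mu p}{r}\lesssim\mu\,p^2\,\tau(p^2-1).
\]
This proves Theorem \ref{t:main}.

For Corollary \ref{c:composite}, write $q=pq'$. Since $p\nmid q'$, the prime $p$ is good for $\Gamma(q')$, and $[\Delta:\Gamma(q)]=p(p^2-1)[\Delta:\Gamma(q')]$. The corollary follows on applying the last bound to $\Gamma(q')$ and using $\tau(p^2-1)\lesssim_\epsilon p^\epsilon$. \qed

\end{document}
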